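\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{Theo}{Theorem}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Theo]{Definition}
\newtheorem{Remark}[Theo]{Remark}

\begin{document}

\title[Free Subgroups of Finite Weighted Index]{Free Subgroups of Finite Weighted Index in Golod-Shafarevich Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Zelmanov, every Golod-Shafarevich pro-$p$-group contains a non-abelian free pro-$p$-group. We show that the free subgroup can be chosen to fill almost the whole group. If a pro-$p$-group has positive weighted deficiency with respect to a valuation $W$, then it has a closed subgroup of finite $W$-index which is free of infinite rank. This settles a problem of Ershov, who asked for a subgroup of finite $W$-index with a non-abelian free quotient. It follows that every Golod-Shafarevich pro-$p$-group has a free subgroup of Hausdorff dimension one, and we give an explicit version of this for $p$-class field towers.
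\end{abstract}
\maketitle

\section{Introduction}

A pro-$p$-group satisfying the condition of Golod and Shafarevich \cite{GS64} is infinite, and much of the later theory of these groups shows that they resemble free groups in further ways. A central result of this kind is Zelmanov's theorem \cite{Ze00} that they contain non-abelian free pro-$p$-groups. That theorem does not say how much of the group a free subgroup can occupy. A natural measure was supplied by Ershov and Jaikin-Zapirain \cite{EJ13}, who attached to a valuation $W$ on a pro-$p$-group weighted versions of deficiency and index, and proved a Schreier formula for them. Baumslag and Pride \cite{BP78} had shown that a discrete group of deficiency at least two has a subgroup of finite index with a non-abelian free quotient. Ershov (\cite{Er12}, Problem 4) asked for the weighted analogue: does a pro-$p$-group of positive $W$-deficiency always have a closed subgroup of finite $W$-index which maps onto a non-abelian free pro-$p$-group?

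We prove that it does, and that the subgroup can itself be taken to be free (Theorem \ref{main}). The group need not be finitely presented, and the proof does not use Zelmanov's theorem. In Section 3 we count generators and relations in open subgroups to find unitriangular quotients which are generated very deep in the filtration. We then build a single subgroup of finite $W$-index having such quotients of every size, and use them to kill its second cohomology. In Section 4 we specialize to the Zassenhaus filtration. There the theorem gives free subgroups of Hausdorff dimension one, with an exponentially small error (Corollary \ref{haus}), and we apply this to class field towers.

\section{Background}

Fix a prime $p$. All subgroups are closed, all homomorphisms are continuous, and $\gen S$ denotes the closed subgroup generated by $S$. We follow the definitions of \cite{EJ13}, written additively.

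A \emph{valuation} on a pro-$p$-group $G$ is a continuous map $W:G\to[0,1)$, vanishing exactly at the identity, such that
\begin{align*}
W(gh)\leq\max\{W(g),W(h)\},\quad W([g,h])\leq W(g)W(h),\quad W(g^p)\leq W(g)^p.
\end{align*}
For a countable set $S$ put $W(S)=\sum_{g\in S}W(g)$. We call $v(g)=-\log W(g)$ the \emph{level} of $g$, and for a subgroup $H$ and a real number $t$ we set
\begin{align*}
H_t=\{h\in H\mid v(h)\geq t\},\qquad H_{t+}=\{h\in H\mid v(h)>t\}.
\end{align*}
These are open normal subgroups of $H$ forming a base at the identity, and only finitely many levels lie below any given bound. The sum $L(H)=\bigoplus_t H_t/H_{t+}$ is a restricted Lie algebra over $\F_p$, and we write $a_t(H)=\dim H_t/H_{t+}$.

\begin{Defn}
Put $Q_t(s)=1+e^{-st}+\cdots+e^{-(p-1)st}$ and
\begin{align*}
c_t(H)=a_t(G)-a_t(H)=\log_p[HG_t:HG_{t+}].
\end{align*}
The \emph{$W$-index} of $H$ in $G$ is $[G:H]_W=\prod_tQ_t(1)^{c_t(H)}$.
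\end{Defn}

The $W$-index is multiplicative in chains of subgroups, and it is finite for open subgroups. For $s,t>0$ we have
\begin{align}\label{Qbounds}
\tfrac12e^{-st}\leq\log Q_t(s)\leq pe^{-st},\qquad 0\leq -Q_t'(s)/Q_t(s)\leq p^2te^{-st},
\end{align}
so $[G:H]_W$ is finite exactly when $\sum c_t(H)e^{-t}$ converges. Since $c_a(HG_t)$ equals $c_a(H)$ for $a<t$ and vanishes otherwise, we also have the increasing limit
\begin{align}\label{limit}
[G:H]_W=\lim_{t\to\infty}[G:HG_t]_W.
\end{align}

Next let $X$ be a countable set with degrees $d(x)>0$ such that $\sum e^{-d(x)}<\infty$. Embed the free pro-$p$-group $F=F(X)$ in the ring of non-commutative power series over $\F_p$ by $x\mapsto1+u_x$, and give $u_x$ degree $d(x)$. We obtain a valuation on $F$ by taking the level of $f$ to be the least degree of a monomial in $f-1$. Inspection of linear terms shows that
\begin{align}\label{frattini}
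F_t\subset\gen{x\in X\mid d(x)\geq t}\,\Phi(F),
\end{align}
where $\Phi$ denotes the Frattini subgroup.

\begin{Defn}
A \emph{weighted presentation} $(X,R)$ of $G$ consists of a surjection $\pi:F(X)\to G$ with $\pi(F_t)=G_t$ for all $t$, and a countable family $R$ of normal generators of $\ker\pi$. Each $r\in R$ carries a number $d(r)>0$ which is at most its level. Put
\begin{align*}
X(s)=\sum_{x\in X}e^{-sd(x)},\qquad R(s)=\sum_{r\in R}e^{-sd(r)}.
\end{align*}
We say that $G$ has \emph{positive $W$-deficiency} if $X(1)-R(1)-1>0$ for some weighted presentation.
\end{Defn}

Allowing $d(r)$ to be smaller than the level of $r$ does not change this notion. Groups of positive $W$-deficiency for some $W$ are also called \emph{generalized Golod-Shafarevich groups}. The classical condition is the case in which $X$ is finite and all the $d(x)$ are equal.

We will use the following weighted form of the theorems of Jennings \cite{Je41} and Lazard \cite{La65}; see \cite{EJ13}, Sections 2 and 3.

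\begin{Theo}\label{jennings}
If $X$ is finite and $F=F(X)$, then $L(F)$ is the free restricted Lie algebra on the classes of the elements of $X$. If $X(1)<1$, then
\begin{align*}
\prod_tQ_t(1)^{a_t(F)}=\frac{1}{1-X(1)}.
\end{align*}
\end{Theo}

For an open subgroup $U$ of $G$, define the finite product
\begin{align*}
J_U(s)=\prod_tQ_t(s)^{c_t(U)}.
\end{align*}
The next result is the weighted Schreier formula of \cite{Er11} and \cite{EJ13}. We need it as an identity of formal sums of exponentials, so we recall the proof.

\begin{Prop}\label{schreier}
Let $(X,R)$ be a weighted presentation of $G$ with $X$ finite. Every open subgroup $U$ has a weighted presentation $(X_U,R_U)$ such that, term by term,
\begin{align*}
X_U(s)-1=(X(s)-1)J_U(s),\qquad R_U(s)=R(s)J_U(s).
\end{align*}
\end{Prop}

\begin{proof}
By induction we may assume $[G:U]=p$. Then $J_U=Q_a$, where $a$ is the largest level of an element outside $U$. Let $F'=\pi^{-1}(U)$. Every generator of degree greater than $a$ lies in $F'$, and by \eqref{frattini} some generator $x$ of degree $a$ does not. Replace each other generator $y\notin F'$ by a product $yx^j\in F'$. Neither this substitution nor its inverse lowers degrees, so levels in $F$ are unchanged.

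Write $[y,{}_ix]$ for the commutator $[y,x,\ldots,x]$ with $i$ copies of $x$. The elements $[y,{}_ix]$ with $0\leq i<p$ generate the same subgroup as the conjugates $y^{x^i}$ with $0\leq i<p$. Hence $F'$ is free on $x^p$ and the $[y,{}_ix]$ with $y\neq x$ and $0\leq i<p$, and $\ker\pi$ is normally generated in $F'$ by the $[r,{}_ix]$. Give these elements the degrees $pa$, $d(y)+ia$ and $d(r)+ia$. The two identities follow.

It remains to see that the level $v'$ defined by the new basis is the restriction of the level $v$ on $F$. Clearly $v'\leq v$. Let $\xi$ and $\bar y$ be the classes of $x$ and $y$ in $L(F)$, and let $\mathfrak m$ be the restricted subalgebra generated by $\xi^{[p]}$ and the $(\ad\xi)^i\bar y$ with $i<p$. It is stable under $\ad\xi$, so $\mathfrak m+\F_p\xi=L(F)$ by Theorem \ref{jennings}. The algebra $L(F')$, formed using $v$, contains $\mathfrak m$ but not $\xi$, and so equals $\mathfrak m$. Thus every $f\in F'$ agrees, up to an element of higher level, with some $f'$ satisfying $v'(f')\geq v(f)$. Successive approximation gives $v'(f)\geq v(f)$.
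\end{proof}

\section{Free Subgroups of Finite Weighted Index}

Until Section \ref{killing} we assume that $G$ has a weighted presentation with $X$ finite and
\begin{align*}
\Delta:=X(1)-R(1)-1>0.
\end{align*}
Let $\delta=\max_{x\in X}d(x)$, and let $\theta>0$ be the least level of an element of $G$. For each open subgroup $U$ we fix a presentation as in Proposition \ref{schreier}, and set
\begin{align*}
I(U)=[G:U]_W,\qquad M(U)=\sum_ac_a(U)\,ae^{-a},\qquad\omega(U,t)=\sum_{x\in X_U,\ d(x)\geq t}e^{-d(x)}.
\end{align*}

\subsection{Counting Generators}

Our first aim is to bound the $W$-index of a subgroup by the weight of a generating set. The following observation will be used three times.

\begin{Lemma}\label{det}
Consider a vector space with a finite basis whose elements have positive weights. Let $f_j$ be vectors and $w_j\geq0$ numbers such that $f_j$ involves only basis elements of weight at most $w_j$. If the span of the $f_j$ projects onto the coordinates in a set $\Omega$ of basis elements, then the total weight of $\Omega$ is at most $\sum w_j$.
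\end{Lemma}

\begin{proof}
Some $|\Omega|$ of the $f_j$ have non-zero determinant in these coordinates. A non-zero term of that determinant matches the elements of $\Omega$ with distinct vectors involving them.
\end{proof}

\begin{Lemma}\label{tail}
For $U$ open, $s>0$ and $t\geq2\delta$, we have
\begin{align*}
\sum_{x\in X_U,\ d(x)\geq t}e^{-sd(x)}\leq\frac{2p^2}{t}X(s)J_U(s)\sum_ac_a(U)\,ae^{-sa}.
\end{align*}
In particular $\omega(U,t)\leq C\,I(U)M(U)/t$, where $C=2p^2X(1)$.
\end{Lemma}

\begin{proof}
Since $J_U$ has constant term $1$, Proposition \ref{schreier} gives $X_U\leq XJ_U$ term by term. A term of $XJ_U$ of degree at least $t$ uses a term of $J_U$ of degree at least $t/2$. The latter terms have sum at most $-2J_U'(s)/t$. Now bound $-J_U'/J_U$ by \eqref{Qbounds}.
\end{proof}

\begin{Lemma}\label{gs}
Let $S\subset G$ be finite, $K=\gen S$ and $t\geq2\delta$. Let $U$ be an open subgroup with $K\subset U\subset KG_t$. Then $U=\gen{S,Y}$ for a finite set $Y$ with $W(Y)\leq\omega(U,t)$, and
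\begin{align*}
\left(\Delta-C\,\frac{M(U)}{t}\right)I(U)\leq W(S).
\end{align*}
\end{Lemma}

\begin{proof}
We have $U=KU_t$. By \eqref{frattini} we may therefore take for $Y$ the images of the $x\in X_U$ with $d(x)\geq t$. Lift the elements of $S\cup Y$ to elements of $F(X_U)$ of the same level. Together with $R_U$, the lifts span the Frattini quotient of $F(X_U)$. By \eqref{frattini} and Lemma \ref{det},
\begin{align*}
X_U(1)\leq R_U(1)+W(S)+\omega(U,t).
\end{align*}
As $X_U(1)-R_U(1)=1+\Delta I(U)$, the result follows from Lemma \ref{tail}.
\end{proof}

\begin{Defn}
A finite set $S\subset G$ is \emph{thick} if $[G:\gen S]_W<\infty$, and \emph{thin} otherwise.
\end{Defn}

\begin{Cor}\label{thick}
If $[G:H]_W<\infty$, then $M(HG_{t+})/t\to0$ as $t\to\infty$. If $S$ is thick, then $[G:\gen S]_W\leq W(S)/\Delta$. In particular, the empty set is thin.
\end{Cor}

\begin{proof}
The quotient $M(HG_{t+})/t=\sum_{a\leq t}c_a(H)e^{-a}(a/t)$ tends to zero by dominated convergence. For the second claim, apply Lemma \ref{gs} to $U=\gen SG_{t+}$ and let $t\to\infty$.
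\end{proof}

\subsection{Unitriangular Quotients}

Let $T_l$ be the group of upper unitriangular matrices of size $l+1$ over $\F_p$. It is generated by the $l$ matrices $1+E_{i,i+1}$. The next lemma finds $T_l$ as a section of the unit group of an algebra with few relations. Weights of letters are extended multiplicatively to words, and the weight of a set of words is the sum of their weights.

\begin{Lemma}\label{algebra}
Let $Y$ be a finite set of letters with weights $w(y)\in(0,1]$, and let $A=\F_p\langle Y\rangle/(Y)^{l+1}$. Let $\rho_j$ be finitely many elements of $A$ without constant term, such that every word in $\rho_j$ has weight at most $w_j>0$. Suppose that
\begin{align*}
w(Y)-\sum w_j\geq b,\qquad\sum w_j\leq\kappa b,\qquad b>l!\,l^3(\kappa+1)
\end{align*}
for some $\kappa>0$. Then there are a quotient $\bar A$ of $A$ in which all the $\rho_j$ vanish, and letters $y_1,\ldots,y_l$, such that the subgroup of $\bar A^\times$ generated by the $1+y_i$ maps onto $T_l$.
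\end{Lemma}

\begin{proof}
We first remove linear terms. Order $Y$ by weight, breaking ties arbitrarily. Let $E$ be the span of the linear parts of the $\rho_j$, and let $Y_0$ be the set of largest letters of non-zero elements of $E$. Then $w(Y_0)\leq\sum w_j$ by Lemma \ref{det}. Dividing by $E$ replaces each letter of $Y_0$ by a combination of letters of $Y'=Y\setminus Y_0$ of no greater weight. We may thus work in $A'=\F_p\langle Y'\rangle/(Y')^{l+1}$. There the $\rho_j$ obey the same weight bounds and have no linear terms, and $\beta:=w(Y')\geq b>1$.

Let $\mathfrak a$ be the ideal of $A'$ generated by the $\rho_j$ and by all words with a repeated letter, and put $\bar A=A'/\mathfrak a$. The ideal is spanned by the words of length at most $l$ with a repeated letter, together with the products $u\rho_ju'$ where $u,u'$ are words of total length at most $l-2$. Every word in $u\rho_ju'$ has weight at most $w(u)w_jw(u')$. Since $\sum_{y\in Y'}w(y)^2\leq\beta$, the weight bounds of this spanning family add up to at most
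\begin{align*}
\sum_{k=2}^l\binom k2\beta^{k-1}+\kappa\beta\sum_{k=0}^{l-2}(k+1)\beta^k\leq l^3(\kappa+1)\beta^{l-1}.
\end{align*}
Let $\mathfrak a_l$ be the intersection of $\mathfrak a$ with the span of the words of length $l$. Choose a set $\Omega$ of such words so that $\mathfrak a_l$ projects isomorphically onto the coordinates in $\Omega$. Then $\Omega$ contains every word of length $l$ with a repeated letter, and $w(\Omega)\leq l^3(\kappa+1)\beta^{l-1}$ by Lemma \ref{det}.

Choose $y_1,\ldots,y_l\in Y'$ independently, taking $y$ with probability $w(y)/\beta$. Any given rearrangement of $y_1\cdots y_l$ lies in $\Omega$ with probability $w(\Omega)/\beta^l<1/l!$. So for some choice no rearrangement lies in $\Omega$. For this choice the $y_i$ are distinct, and the $l!$ rearrangements are linearly independent in $\bar A$.

In fact all the repetition-free words in the $y_i$ are independent. Given a dependence, take a shortest word occurring in it, and multiply on the right by the $y_i$ missing from that word. This gives a non-trivial dependence among the rearrangements, which is impossible. The subalgebra generated by the $y_i$ is therefore the free algebra modulo the words with a repeated letter. Those words vanish under $y_i\mapsto E_{i,i+1}$, and this gives the required surjection.
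\end{proof}

We will apply the lemma to an open subgroup $U$. The weights $e^{-d(x)}$ do not suffice, because $b$ must be large while $I(U)$ has to stay bounded. We use instead the weights $e^{-sd(x)}$ with $s$ slightly less than $1$. The series $R(s)$ may then diverge, but only relators of bounded degree can affect words of length at most $l$.

\begin{Prop}\label{key}
Let $l\geq1$, $\eps>0$ and $I_0>1$, and let $S_\infty\subset G$ be countable with $W(S_\infty)<\infty$. There is a number $t_0$ with the following property. Suppose that $t\geq t_0$, that $U$ is a subgroup satisfying
\begin{align*}
G_{t+}\subset U,\qquad I(U)\leq I_0,\qquad M(U)\geq\eps t,
\end{align*}
and that $S\subset S_\infty\cap U$ is finite. Let $N$ be the normal subgroup of $U$ generated by $S$ and the images of the $x\in X_U$ with $d(x)<t$. Then there are an open subgroup $V$ with $N\subset V\subset U$ and a surjection $V\to T_l$ which is trivial on $N$.
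\end{Prop}

\begin{proof}
We begin by choosing constants. Put $B=2\log I_0$, $\gamma=\eps/(2B)$ and $\kappa=2X(1)/\Delta$. Take $\lambda>0$ so large that $J_0:=\exp(\eps e^{\gamma\lambda}/4)$ satisfies
\begin{align}\label{lambda}
\tfrac14\Delta J_0\geq e^\lambda X(1)I_0+W(S_\infty)+1,\qquad\tfrac12\Delta J_0>l!\,l^3(\kappa+1).
\end{align}
Next take $m\geq1$ with $2p^2X(1/2)Be^\lambda/m\leq\Delta/8$. For $t\geq\max\{2\lambda,2\delta\}$ put $s=1-\lambda/t$. If $a\leq lmt$, then $e^{-sa}\leq e^{\lambda lm}e^{-a}$. By dominated convergence we can therefore choose $t_0\geq\max\{2\lambda,2\delta\}$ so that for all $t\geq t_0$,
\begin{align}\label{dominated}
\sum_{\substack{r\in R\\d(r)\leq lmt}}e^{-sd(r)}\leq R(1)+\frac\Delta8,\qquad\sum_{\substack{g\in S_\infty\\v(g)\leq lmt}}e^{-sv(g)}\leq W(S_\infty)+1.
\end{align}

Now let $t$, $U$ and $S$ be as in the statement, and write $c_a=c_a(U)$ and $J=J_U(s)$. We have $c_a=0$ for $a>t$, and $\sum c_ae^{-a}\leq B$ by \eqref{Qbounds}. The levels $a<\gamma t$ contribute at most $\gamma B=\eps/2$ to $M(U)/t$, so $\sum_{a\geq\gamma t}c_ae^{-a}\geq\eps/2$. It follows that
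\begin{align*}
\log J\geq\frac12\sum_ac_ae^{-a}e^{\lambda a/t}\geq\frac\eps4e^{\gamma\lambda},
\end{align*}
that is, $J\geq J_0$.

Let $Y=\{x\in X_U\mid t\leq d(x)<mt\}$, and put $w(x)=e^{-sd(x)}$. The whole of $X_U$ has weight $X_U(s)\geq(X(1)-1)J$. The generators of degree less than $t$ have total weight at most $e^\lambda X_U(1)\leq e^\lambda X(1)I_0$. Since $\sum c_aae^{-sa}\leq Be^\lambda t$, Lemma \ref{tail} shows that those of degree at least $mt$ have total weight at most $\Delta J/8$. Hence
\begin{align}\label{letters}
w(Y)\geq\left(X(1)-1-\frac\Delta8\right)J-e^\lambda X(1)I_0.
\end{align}

Let $A=\F_p\langle Y\rangle/(Y)^{l+1}$. Define $\phi:F(X_U)\to A^\times$ by $\phi(x)=1+x$ for $x\in Y$, and $\phi(x)=1$ for the other generators. Enlarge $R_U$ by one lift of each $g\in S\setminus\{1\}$, chosen of level $v(g)$ and given that degree. For $r$ in the enlarged family, every word in $\rho_r:=\phi(r)-1$ has degree at least $d(r)$, and hence weight at most $w_r:=e^{-sd(r)}$. If $d(r)>lmt$, then $\rho_r=0$. Finitely many $r$ remain, and for these Proposition \ref{schreier} and \eqref{dominated} give
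\begin{align}\label{relators}
\sum w_r\leq\left(R(1)+\frac\Delta8\right)J+W(S_\infty)+1.
\end{align}
By \eqref{lambda}, \eqref{letters} and \eqref{relators}, we have $w(Y)-\sum w_r\geq\Delta J/2$ and $\sum w_r\leq X(1)J$. So Lemma \ref{algebra} applies with $b=\Delta J/2$. The resulting map from $F(X_U)$ to the finite group $\bar A^\times$ factors through $U/N$, and its image contains the $1+y_i$. Take for $V$ the preimage in $U$ of the subgroup they generate.
\end{proof}

\subsection{Thin Sets}

To use Proposition \ref{key} repeatedly, we need thin sets which look thick down to a very deep level. We obtain them by adding elements for as long as the set stays thin, and exchanging the elements that cannot be added for deeper ones.

\begin{Lemma}\label{push}
Let $S\subset G$ and $Z\subset G_n$ be finite, with $|Z|\leq l$. There is a finite set $Z'\subset G_{n+\theta}$ such that $\gen{S,Z'}$ is an open subgroup of $\gen{S,Z}$ and
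\begin{align*}
W(Z')\leq k_l(1+W(S))e^{-n},\qquad\text{where }k_l=(l+1)(p+1)^l.
\end{align*}
\end{Lemma}

\begin{proof}
Suppose a group is generated by a finite family $T$ and an element $z\in G_n$. As in the proof of Proposition \ref{schreier}, the family $T$ together with $z^p$ and the $[y,{}_iz]$ for $y\in T$ and $1\leq i<p$ generates a subgroup of index at most $p$. The new elements lie in $G_{n+\theta}$ and have total weight at most $p(1+W(T))e^{-n}$.

Starting from the family made up of $S$ and $Z$, make this exchange for each element of $Z$ in turn, and let $Z'$ consist of all the new elements. One plus the weight of the family is initially at most $(l+1)(1+W(S))$, and each exchange multiplies it by at most $p+1$. Summing over the exchanges gives the bound.
\end{proof}

Call a pair $(S,Y)$ of finite subsets of $G$ \emph{admissible} if $S$ is thin and $\gen{S,Y}$ is open. Put $C_l=1+k_l/(1-e^{-\theta})$.

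\begin{Lemma}\label{critical}
Let $(S,Y)$ be admissible, let $V=\gen{S,Y}$, and let $l\geq1$. There are thin sets $S\subset S_1\subset S_2\subset\cdots$ in $V$, with union $S_\infty$, and numbers $n_i\to\infty$ such that
\begin{enumerate}
\item[(a)] $1+W(S_\infty)\leq(1+W(S))\exp(C_lW(Y))$;
\item[(b)] $S_i\cup Z$ is thin whenever $Z\subset V_{n_i+}$ and $|Z|\leq l$;
\item[(c)] $M(\gen{S_i}G_{n_i+})/n_i\to0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start with $S_0=S$ and $Y_0=Y$. Suppose that $S_{i-1}$ is thin and that $S_{i-1}\cup Y_{i-1}$ is a thick subset of $V$. Let $S_i$ be a maximal thin set between these two. Then $S_i\cup\{y\}$ is thick for some $y\in Y_{i-1}$.

Consider the numbers $n$ for which there is a set $Z\subset V_n$ with $|Z|\leq l$ and $S_i\cup Z$ thick. They include $v(y)$. For each of them, Corollary \ref{thick} gives
\begin{align}\label{bounded}
[G:\gen{S_i}G_n]_W\leq[G:\gen{S_i,Z}]_W\leq(W(S_i)+l)/\Delta.
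\end{align}
As $S_i$ is thin, \eqref{limit} shows that these numbers are bounded. As the set of levels is discrete, there is a largest one, which we call $n_i$. This gives (b). Apply Lemma \ref{push} to $S_i$ and a set $Z$ belonging to $n_i$. We obtain $Y_i\subset V_{n_i+\theta}$ such that $S_i\cup Y_i$ is thick and $W(Y_i)\leq k_l(1+W(S_i))e^{-n_i}$, and the construction continues.

By construction $e^{-n_1}\leq W(Y)$ and $n_{i+1}\geq n_i+\theta$. Moreover $W(S_1)\leq W(S)+W(Y)$ and
\begin{align*}
1+W(S_{i+1})\leq(1+W(S_i))(1+k_le^{-n_i})\qquad(i\geq1),
\end{align*}
which proves (a). Finally let $H=\gen{S_\infty}$. By (a), \eqref{bounded} and \eqref{limit}, it has finite $W$-index. Since $S_\infty\setminus S_i\subset G_{n_i+}$, we have $\gen{S_i}G_{n_i+}=HG_{n_i+}$. So (c) follows from Corollary \ref{thick}.
\end{proof}

Combining this with Proposition \ref{key} gives the inductive step.

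\begin{Prop}\label{step}
Let $(S,Y)$ be admissible, $l\geq1$ and $\eta>0$. There are an admissible pair $(S',Y')$ with $S\subset S'$ and $\gen{S',Y'}\subset\gen{S,Y}$, and a number $t\geq l$, such that
\begin{enumerate}
\item[(i)] $W(Y')\leq\eta$ and $1+W(S')\leq(1+W(S))\exp(C_lW(Y)+\eta)$;
\item[(ii)] $[G:\gen{S'}G_t]_W\leq2W(S')/\Delta$;
\item[(iii)] some homomorphism $\gen{S',Y'}\to T_l$ maps $S'\cap G_t$ to a generating set.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $V$, $S_i$, $S_\infty$ and $n_i$ from Lemma \ref{critical}, and put $I_0=2+2W(S_\infty)/\Delta$. Choose $\eps>0$ so small that
\begin{align*}
2C\eps\leq\Delta/2,\qquad2CI_0\eps\leq1/2,\qquad2CI_0\eps\,(1+2X(1)I_0)\leq\eta.
\end{align*}
Let $t_0$ be given by Proposition \ref{key}. Fix $i$ so large that, with $K=\gen{S_i}$,
\begin{gather*}
n_i\geq\max\{t_0,l,2\delta\},\qquad e^{-n_i}\leq\min\{\eps,\eta/l\},\\
G_{n_i}\subset V,\qquad M(KG_{n_i+})<\eps n_i.
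\end{gather*}

If $M(KG_{t+})<\eps t$ held for all $t\geq n_i$, then Lemma \ref{gs} would bound $I(KG_{t+})$ independently of $t$, and $S_i$ would be thick. Since $t\mapsto M(KG_{t+})$ is a right-continuous step function, there is thus a least $t>n_i$ with $M(KG_{t+})\geq\eps t$. For this $t$ we have $M(KG_t)<\eps t$. Descend from $KG_t$ to $KG_{t+}$ in steps of index $p$. Each step increases $M$ by $te^{-t}\leq\eps t$, so we meet a subgroup $U$ with
\begin{align*}
KG_{t+}\subset U\subset KG_t\subset V,\qquad\eps t\leq M(U)\leq2\eps t.
\end{align*}
Lemmas \ref{gs} and \ref{tail} give
\begin{align}\label{Ubounds}
I(U)\leq2W(S_i)/\Delta\leq I_0,\qquad\omega:=\omega(U,t)\leq2CI_0\eps\leq1/2.
\end{align}

Apply Proposition \ref{key} to $U$ and $S_i$. We obtain subgroups $K\subset N\subset V'\subset U$, with $V'$ open, and a surjection $V'\to T_l$ which is trivial on $N$. Since $V'=KV'_t$, there is a set $Z\subset V'_t$ of $l$ elements whose images generate $T_l$. Put $S'=S_i\cup Z$. This set is thin by Lemma \ref{critical}(b), and $W(S')\leq W(S_\infty)+\eta$. By Lemma \ref{gs} we have $V'=\gen{S',Y'}$ for a finite set $Y'$ with $W(Y')\leq\omega(V',t)$. All the assertions now follow once we show that $\omega(V',t)\leq\eta$.

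Let $F^*$ be the free group on the $x\in X_U$ with $d(x)\geq t$. The map $F(X_U)\to U/N$ factors through the retraction onto $F^*$. Hence $F^*_a$ maps onto $U_aN/N$ for all $a$, and $a_a(U)-a_a(N)\leq a_a(F^*)$. By Theorem \ref{jennings},
\begin{align*}
[U:V']_W\leq[U:N]_W\leq\frac1{1-\omega}\leq1+2\omega.
\end{align*}
Further, $V'G_t=UG_t$, so $J_{V'}$ and $J_U$ have the same terms of degree less than $t$. By Proposition \ref{schreier} so do $X_{V'}(s)$ and $X_U(s)$. Therefore
\begin{align*}
\omega(V',t)=\omega+(X(1)-1)(I(V')-I(U))\leq\omega\,(1+2X(1)I_0)\leq\eta
\end{align*}
by \eqref{Ubounds} and the choice of $\eps$.
\end{proof}

\subsection{Killing Cohomology}\label{killing}

We now drop the assumption that $X$ is finite.

\begin{Defn}
A subgroup $H$ of $G$ is \emph{rich} if for all $l$ and $n$ there is a homomorphism $H\to T_l$ which maps $H_n$ onto $T_l$.
\end{Defn}

An open subgroup of a rich group $H$ is rich, since it contains $H_n$ for large $n$.

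\begin{Prop}\label{rich}
A pro-$p$-group $G$ of positive $W$-deficiency has a rich subgroup of finite $W$-index.
\end{Prop}

\begin{proof}
Let $(X,R)$ be a weighted presentation with $X(1)-R(1)-1>0$, and suppose first that $X$ is finite. The pair $(S^{(0)},Y^{(0)})=(\emptyset,\pi(X))$ is admissible by Corollary \ref{thick}. For $l=1,2,\ldots$, apply Proposition \ref{step} to $(S^{(l-1)},Y^{(l-1)})$ with $\eta=2^{-l}/C_{l+1}$, obtaining $(S^{(l)},Y^{(l)})$ and $t_l\geq l$. By (i), the weights $W(S^{(l)})$ are bounded.

Let $H$ be generated by the union of the $S^{(l)}$. It has finite $W$-index by (ii) and \eqref{limit}. It lies in every $\gen{S^{(l)},Y^{(l)}}$, so by (iii) there is a homomorphism $H\to T_l$ mapping $H_{t_l}$ onto $T_l$. Since $T_l$ maps onto $T_k$ for $k\leq l$, the group $H$ is rich.

In general, choose a finite set $X_0\subset X$ with $X_0(1)-R(1)-1>0$. Let $\bar G$ be the quotient of $G$ obtained by killing the other generators, with the valuation for which $\bar G_t$ is the image of $G_t$. Killing generators does not lower the level of any relator, so the first case gives a rich subgroup $\bar H$ of finite $W$-index in $\bar G$. Let $H$ be its preimage in $G$. Then $[G:HG_t]=[\bar G:\bar H\bar G_t]$, and $H_t$ maps onto $\bar H_t$, for all $t$. So $H$ is rich and has the same $W$-index as $\bar H$.
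\end{proof}

The last ingredient is a group-theoretic form of the field crossing argument (see \cite{FJ08}).

\begin{Lemma}\label{glue}
Let $H$ be rich, and let $\alpha\in H^2(H,\F_p)$, $\eps>0$ and $n_0$ be given. There is an open subgroup $H'$ of $H$ such that $[H:H']_W\leq1+\eps$, $H'H_{n_0}=H$, and $\alpha$ restricts to zero on $H'$.
\end{Lemma}

\begin{proof}
The class $\alpha$ is inflated along a surjection $\phi:H\to\Gamma$, with $\Gamma$ finite, from the class of a central extension $q:P\to\Gamma$ with kernel $\F_p$. Embed the finite $p$-group $P$ in some $T_l$. Take $n\geq n_0$ with $\phi(H_n)=1$, and take $\psi:H\to T_l$ with $\psi(H_n)=T_l$. Define
\begin{align*}
H'=\{h\in H\mid\psi(h)\in P\text{ and }q(\psi(h))=\phi(h)\}.
\end{align*}
This is the preimage of a subgroup of $T_l\times\Gamma$, so its index is at most $p^k:=|T_l||\Gamma|$. On $H'$ the map $\phi$ lifts to $P$, so $\alpha$ restricts to zero.

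Given $h\in H$, we can choose $u\in H_n$ with $\psi(hu)\in q^{-1}(\phi(h))$, and then $hu\in H'$. Thus $H'H_n=H$, and $a_t(H')=a_t(H)$ for $t<n$. It follows that $[H:H']_W\leq Q_n(1)^k$. As $k$ does not depend on $n$, this is at most $1+\eps$ for large $n$.
\end{proof}

We can now prove the main result.

\begin{Theo}\label{main}
Let $G$ be a pro-$p$-group with a valuation $W$, and suppose that $G$ has positive $W$-deficiency. Then $G$ has a closed subgroup $E$ with $[G:E]_W<\infty$ which is a free pro-$p$-group of countably infinite rank. In particular, $E$ maps onto every countably based pro-$p$-group.
\end{Theo}

\begin{proof}
Let $H^{(0)}$ be given by Proposition \ref{rich}. We use Lemma \ref{glue} to build a chain $H^{(0)}\supset H^{(1)}\supset\cdots$, each term open in the previous one, with $[H^{(j)}:H^{(j+1)}]_W\leq1+2^{-j}$. Each $H^{(j)}$ is countably based, so $H^2(H^{(j)},\F_p)$ is countable. By a diagonal enumeration we can arrange that every class on every $H^{(j)}$ restricts to zero on some later term.

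Since $H^{(j)}$ is rich, we may also fix a surjection $H^{(j)}\to\F_p^j$ when that term is constructed. It is trivial on $H^{(j)}_n$ for some $n$. Taking $n_0\geq n$ at all subsequent steps keeps it surjective on all later terms.

Let $E=\bigcap_jH^{(j)}$. By compactness, for each $t$ we have $EG_t=H^{(j)}G_t$ for large $j$. So \eqref{limit} gives
\begin{align*}
[G:E]_W\leq[G:H^{(0)}]_W\prod_{j\geq0}(1+2^{-j})<\infty.
\end{align*}
We have $H^2(E,\F_p)=\varinjlim H^2(H^{(j)},\F_p)=0$, so $E$ is free (\cite{Se97}, I.2.2 and I.4.2). Again by compactness $E$ maps onto $\F_p^j$ for every $j$, so its rank is infinite.
\end{proof}

\section{Hausdorff Dimension and Class Field Towers}

Let $G=D_1\supset D_2\supset\cdots$ be the Zassenhaus filtration of a finitely generated pro-$p$-group. The \emph{Hausdorff dimension} of a subgroup $E$ with respect to this filtration is the lower limit of $\log[ED_n:D_n]/\log[G:D_n]$. For free and Demushkin groups these dimensions were studied in \cite{GGK}.

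\begin{Cor}\label{haus}
Suppose that $G$ has a presentation with $d$ generators and $r_k$ relators of Zassenhaus degree $k$, and that
\begin{align*}
\Delta=d\tau-\sum_kr_k\tau^k-1>0
\end{align*}
for some $\tau\in(0,1)$. Then $G$ has a free pro-$p$ subgroup $E$ of infinite rank such that
\begin{align*}
\log_p[G:ED_n]=o(\tau^{-n}),\qquad\text{whereas}\qquad\log_p[G:D_n]\geq\frac\Delta d\,\tau^{-n}-1.
\end{align*}
In particular, $E$ has Hausdorff dimension one.
\end{Cor}

\begin{proof}
Give every generator the degree $-\log\tau$, so that $W=\tau^n$ on $D_n\setminus D_{n+1}$. The subgroup $E$ of Theorem \ref{main} satisfies $\sum_i\tau^i\log_p[ED_i:ED_{i+1}]<\infty$. The first estimate follows by dominated convergence.

For the second, let $[G:D_n]=p^m$, and let $N$ be the preimage of $D_n$ in the free group $F$. Choose normal subgroups $F=N_0\supset\cdots\supset N_m=N$ with successive indices $p$. If $N_i$ has $k$ normal generators $z,z_2,\ldots,z_k$, we may assume that all but $z$ lie in $N_{i+1}$. Then $z_2,\ldots,z_k$, $z^p$ and the $d$ commutators $[z,x]$ normally generate $N_{i+1}$. So $N$ needs at most $d(m+1)$ normal generators, and these can be selected from the given relators and $D_n(F)$. Thus $G/D_n$ is obtained by adding relators of total weight at most $d(m+1)\tau^n$. A finite group cannot have positive $W$-deficiency, by Corollary \ref{thick}. Hence $d(m+1)\tau^n\geq\Delta$.
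\end{proof}

\begin{Remark}
The hypothesis persists when $\tau$ is decreased slightly, and the second estimate does not involve $E$. So the ratio $\log[G:ED_n]/\log[G:D_n]$ tends to zero exponentially fast.
\end{Remark}

The corollary applies to every $p$-class field tower whose Galois group satisfies the Golod-Shafarevich condition. We make one case explicit. For a number field $k$, let $k^\infty$ be its maximal unramified pro-$p$ extension, and let $k_n$ be the fixed field of the $n$-th Zassenhaus subgroup of $\Gal(k^\infty/k)$.

\begin{Cor}\label{towers}
Let $p$ be odd, and let $k$ be an imaginary quadratic field whose class group has $p$-rank at least $3$. There is a field $L$ between $k$ and $k^\infty$ such that $\Gal(k^\infty/L)$ is a free pro-$p$-group of infinite rank and
\begin{align*}
\log_p[L\cap k_n:k]=O(1.36^n),\qquad\text{whereas}\qquad\log_p[k_n:k]\gg2.5^n
\end{align*}
as $n\to\infty$.
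\end{Cor}

\begin{proof}
Let $d\geq3$ be the $p$-rank. By Shafarevich \cite{Sh63} and Koch and Venkov \cite{KV75}, the group $\Gal(k^\infty/k)$ has a presentation with $d$ generators and $d$ relators, all of Zassenhaus degree at least $3$. So Corollary \ref{haus} applies whenever $\tau-\tau^3>1/3$. Let $L$ be the fixed field of the subgroup $E$ obtained from $\tau=0.74$, and use $\tau=0.4$ for the second estimate.
\end{proof}

\section{Concluding Remarks}

In Theorem \ref{main}, finite $W$-index cannot be replaced by finite index, even if one asks only for a free quotient. Every open subgroup of the groups in Corollary \ref{towers} has finite abelianization, by the finiteness of class numbers.

Nor can the freeness of $E$ be detected in the graded Lie algebra in general. Start with a free pro-$p$-group $F$ of rank two with its Zassenhaus filtration. Following Golod's method (see \cite{Er12}), impose a relator $f^{p^k}$ for one representative $f$ of each non-zero homogeneous element of $L(F)$. If the exponents grow fast enough, the resulting group $G$ is Golod-Shafarevich. Every homogeneous element of $L(G)$ is then killed by a power of the $p$-map. The same holds in $L(E)$, although $E$ is free.

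Finally, the subgroups of Lemma \ref{glue} are preimages of graphs of homomorphisms, and there is no reason for them to be normal. We do not know which groups of positive $W$-deficiency have a free \emph{normal} subgroup of finite $W$-index.

\begin{thebibliography}{99}

\bibitem{BP78} B. Baumslag and S. J. Pride, \emph{Groups with two more generators than relators}, J. London Math. Soc. (2) \textbf{17} (1978), 425--426.

\bibitem{Er11} M. Ershov, \emph{Kazhdan quotients of Golod-Shafarevich groups}, with appendices by A. Jaikin-Zapirain, Proc. Lond. Math. Soc. (3) \textbf{102} (2011), 599--636.

\bibitem{Er12} M. Ershov, \emph{Golod-Shafarevich groups: a survey}, Internat. J. Algebra Comput. \textbf{22} (2012); arXiv:1206.0490.

\bibitem{EJ13} M. Ershov and A. Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. \textbf{677} (2013), 71--134.

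\bibitem{FJ08} M. D. Fried and M. Jarden, \emph{Field Arithmetic}, third edition, Springer, 2008.

\bibitem{GGK} O. Garaialde Oca\~na, A. Garrido and B. Klopsch, \emph{Pro-$p$ groups of positive rank gradient and Hausdorff dimension}, arXiv:1901.03101.

\bibitem{GS64} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{Je41} S. A. Jennings, \emph{The structure of the group ring of a $p$-group over a modular field}, Trans. Amer. Math. Soc. \textbf{50} (1941), 175--185.

\bibitem{KV75} H. Koch and B. B. Venkov, \emph{\"Uber den $p$-Klassenk\"orperturm eines imagin\"ar-quadratischen Zahlk\"orpers}, Ast\'erisque \textbf{24--25} (1975), 57--67.

\bibitem{La65} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{26} (1965).

\bibitem{Se97} J.-P. Serre, \emph{Galois Cohomology}, Springer, 1997.

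\bibitem{Sh63} I. R. Shafarevich, \emph{Extensions with prescribed ramification points}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{18} (1963), 71--95.

\bibitem{Ze00} E. Zelmanov, \emph{On groups satisfying the Golod-Shafarevich condition}, in: New Horizons in pro-$p$ Groups, Progr. Math. \textbf{184}, Birkh\"auser, 2000, 223--232.

\end{thebibliography}

\end{document}
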